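\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\title{\bf Modular invariance of intertwining operators without $C_2$-cofiniteness}
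\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be an arbitrary vertex operator algebra. We prove that every formal genus-one $n$-point conformal block for $V$ is a shifted pseudo-$q$-trace of a product of $n$ (logarithmic) intertwining operators, over an associative algebra which may be infinite dimensional. We then obtain two modular invariance theorems. The first extends Huang's theorem on intertwining operators from $C_2$-cofinite to quasi-lisse vertex operator algebras. The second concerns strongly finitely generated vertex operator algebras of CFT type with only finitely many lowest weights: their trace functions converge, and the modular transforms of these functions are pseudo-$q$-traces. In particular, Zhu's modular invariance theorem holds for every rational, strongly finitely generated vertex operator algebra of CFT type, with no assumption of $C_2$-cofiniteness.
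\end{abstract}

\section{Introduction}

Huang proved in \cite{H3} that, for a $C_2$-cofinite vertex operator algebra without negative weights, the shifted pseudo-$q$-traces of products of intertwining operators span a modular invariant space. In this paper we show that modular invariance holds far beyond the $C_2$-cofinite case.

The finiteness condition goes back to Zhu \cite{Z}, who proved in 1990 that the trace functions of a rational and $C_2$-cofinite vertex operator algebra span a representation of $SL(2,\Z)$. Rationality is conjectured to imply $C_2$-cofiniteness (see \cite{DLM1}). To our knowledge this is still open; see \cite{SY} for recent special cases. In 2002, Miyamoto \cite{M} treated the non-rational case by introducing pseudo-traces. In 2003, Huang \cite{H1} extended Zhu's theorem to intertwining operators. Fiordalisi \cite{F} proved the convergence of pseudo-traces of logarithmic intertwining operators, and their modular invariance was established in \cite{H3} in 2023. Since then, Gui and Zhang \cite{GZ1} have proved a sewing-factorization theorem in all genera and have used it in \cite{GZ2} to parametrize the vacuum blocks on the torus; see also Steffen \cite{St}. All these works assume $C_2$-cofiniteness.

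Less is known without this assumption. Arakawa and Kawasetsu \cite{AK} showed that the characters of a quasi-lisse vertex operator algebra satisfy modular linear differential equations. Shan, Yan and Zhu \cite{SYZ} constructed the associated flat bundle of one-point vacuum coinvariants. Arakawa, van Ekeren and Li \cite{AEL} showed that one-point blocks twisted by a line bundle are spanned by traces, under a semisimplicity hypothesis and in the presence of a suitable current. These results do not express the untwisted blocks in terms of modules, and they do not treat intertwining operators.

We prove three results. The first (Theorem \ref{factorization}) has no hypothesis on $V$: the formal genus-one $n$-point conformal blocks are exactly the pseudo-traces of products of $n$ intertwining operators. Here the algebra over which a pseudo-trace is taken may be infinite dimensional.

The second (Theorem \ref{mod-inv}) gives convergence, analytic extension and modular invariance of these pseudo-traces for every $n$, whenever one explicit quotient of the inserted modules is finite dimensional. This covers all $C_1$-cofinite modules for all quasi-lisse vertex operator algebras of CFT type, and all $C_2$-cofinite modules for vertex operator algebras with arbitrary weights. It contains \cite[Theorem 5.5]{H3}. Infinite-dimensional algebras cannot be avoided, even for affine $\mathfrak{sl}_2$ (Proposition \ref{example}).

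The third (Theorems \ref{exp-type} and \ref{zhu}) makes no assumption on the size of $V/C_2(V)$ beyond finite generation. Suppose that $V$ is of CFT type and strongly finitely generated, and that its irreducible $\N$-graded weak modules have only finitely many lowest weights. Then the trace functions of the irreducible ordinary modules converge, and their modular transforms are pseudo-traces. If $V$ is rational, the trace functions span a representation of $SL(2,\Z)$. When all irreducible $\N$-graded weak modules are ordinary, the condition on lowest weights is also necessary (Proposition \ref{necessary}).

Two questions are left open. For rational $V$, we do not remove strong finite generation. Also, in the setting of the third result we prove modular invariance for one-point blocks with an arbitrary inserted module under a growth condition, but we verify this condition only for traces of vertex operators. The convergence of traces of general intertwining operators in that setting is not proved.

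Here is a sketch of the proofs. We expand an $n$-point block at the point where the torus degenerates to a cycle of $n$ spheres. Its coefficients form a symmetric linear function on a cyclic tensor product of bimodules, and hence on a truncated tensor algebra, whose regular representation supplies the modules and intertwining operators. The bimodules are variants of those of Dong--Jiang \cite{DJ} and Huang \cite{H2}, over a truncation of the enveloping algebra of Frenkel--Zhu \cite{FZ}. We construct them with rational functions, as in Li's regular representations \cite{L}. For $n=1$ the tensor algebra is the square-zero extension used by Fiordalisi and in \cite{H3}. The second result then follows by the method of differential equations of \cite{Z} and \cite{H1}, together with an argument of Etingof and Schedler \cite{ES}.

For the third result no finite system of differential equations is available. Instead, a polynomial relation for the conformal vector in Zhu's algebra gives an infinite system, each step of which gains a factor $q$ at a controlled cost. It shows that the obstruction to a $q$-expansion decays faster than exponentially, and the Phragm\'en--Lindel\"of principle forces the obstruction to vanish. The a priori bound needed here comes from a norm, depending on the level, in which all modes are polynomially bounded. For affine algebras, norm estimates on zero modes are used to prove convergence in \cite{HoLZ}.

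The paper is organized as follows. Section 2 defines pseudo-traces and conformal blocks. Sections 3, 4 and 5 prove the three results. Section 6 discusses the necessity of the hypotheses. Appendix A contains the growth estimate.

\section{Pseudo-traces and genus-one conformal blocks}

In this section we rewrite the Jacobi identity on the cylinder, define pseudo-traces and blocks, and show that pseudo-traces are formal blocks.

\subsection{Modules and intertwining operators}

Let $V$ be a vertex operator algebra of central charge $c$. Its weights are bounded below but may be negative. We write $Y(v,y)=\sum_m v_{(m)}y^{-m-1}$. We say that $V$ is of \emph{CFT type} if it has no negative weights and $V_{(0)}=\C\one$.

By a \emph{module} we mean a generalized $V$-module whose weights lie in a finite union of sets $h+\N$ and on which the nilpotent part of $L(0)$ is a nilpotent operator. Its weight spaces may be infinite dimensional. We denote their product by $\overline{M}$. Intertwining operators may contain logarithms.

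We use the invertible operators $\U(x)=x^{L(0)}\U(1)$ of \cite[Section 1]{H1}. They satisfy $\U(1)\one=\one$, $\U(1)\omega=(2\pi i)^2(\omega-\frac{c}{24}\one)$ and
\begin{equation}\label{U}
\U(1)Y(v,y)=Y(e^{2\pi iyL(0)}\U(1)v,\,e^{2\pi iy}-1)\,\U(1).
\end{equation}
On an $\N$-graded weak module define $v_{[a]}$ by $Y(\U(t)v,t)=\sum_{a\in\Z}v_{[a]}t^{-a}$. This operator lowers the degree by $a$. For $\varpi=(2\pi i)^{-2}\omega$ we have $\varpi_{[0]}=L(0)-\frac{c}{24}$.

Put $s=e^{2\pi iy}$ and
$$\OO=\C[s,s^{-1},(s-1)^{-1}],\qquad \OO_+=\{f\in\OO\mid f(0)=f(\infty)=0\},\qquad f_0=\frac{s}{s-1}.$$
The expansions of $f\in\OO$ at $0$ and $\infty$ are written $\sum_a f^0_as^a$ and $\sum_a f^\infty_as^a$. For a Laurent series $f$ in $y$, in particular for $f\in\OO$, put
$$v(f)=2\pi i\res_y f\,Y(v,y).$$

\begin{lemma}\label{cylinder}
(1) Let $W,M,M'$ be modules. The formula $\Y(\U(x)w,x)=x^{L(0)}I(w)x^{-L(0)}$ is a bijection between the intertwining operators $\Y$ of type $\binom{M'}{WM}$ and the linear maps $I:W\to\mathrm{Hom}(M,\overline{M'})$ such that
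\begin{equation}\label{jac}
I(v(f)w)=\sum_a f^\infty_a\,v_{[a]}I(w)-\sum_a f^0_a\,I(w)v_{[a]}\qquad(v\in V,\ f\in\OO).
\end{equation}

(2) An $\N$-graded weak module is the same as an $\N$-graded space with operators $v_{[a]}$ of degree $-a$, linear in $v$, such that $\one_{[a]}=\delta_{a,0}$ and
\begin{equation}\label{J}
(u(g)v)_{[b]}=\sum_a g^\infty_a\,u_{[a]}v_{[b-a]}-\sum_a g^0_a\,v_{[b-a]}u_{[a]}\qquad(u,v\in V,\ g\in\OO).
\end{equation}
\end{lemma}
\begin{proof}
The Jacobi identity for $\Y(\cdot,1)$ says that, for homogeneous $u$ and $h\in\OO$,
$$\Y(\res_xh(1+x)Y(u,x)w,1)=\res_t\Big(\sum_ah^\infty_at^a\,Y(u,t)\Y(w,1)-\sum_ah^0_at^a\,\Y(w,1)Y(u,t)\Big).$$
Take $u=\U(1)v$ and $h=s^{\wt u-1}f$, and replace $w$ by $\U(1)w$. By \eqref{U} this becomes \eqref{jac}. Conversely, conjugation by $x^{L(0)}$ recovers the full Jacobi identity, and the case $u=\omega$, $h=s$ gives the $L(-1)$-derivative property (compare \cite[Proposition 4.8]{HLZ}). Part (2) is the same computation with $W=V$, conjugating by the grading instead of $L(0)$.
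\end{proof}

\subsection{Shifted pseudo-$q$-traces}

Let $P$ be a unital associative algebra, of any dimension, and let $\phi$ be a linear function on $P$ with $\phi(ab)=\phi(ba)$. A finitely generated projective right $P$-module $U$ has a projective basis, that is, finitely many $u_\alpha\in U$ and $\lambda_\alpha\in\mathrm{Hom}_P(U,P)$ with $u=\sum u_\alpha\lambda_\alpha(u)$ for all $u$. The Hattori--Stallings trace $\tr^\phi f=\sum\phi(\lambda_\alpha(fu_\alpha))$ of $f\in\mathrm{End}_PU$ is independent of this basis and is cyclic.

Fix modules $W_1,\dots,W_n$ with $n\ge1$ and put $\bW=W_1\otimes\cdots\otimes W_n$. A \emph{datum} consists of:
\begin{itemize}
\item a pair $(P,\phi)$ as above;
\item modules $M_0=M_n,M_1,\dots,M_{n-1}$, and a right action of $P$ on $M_0$ by $V$-module maps for which every weight space is finitely generated and projective;
\item intertwining operators $\Y_j$ of type $\binom{M_{j-1}}{W_jM_j}$ such that the coefficients of all products $\Y_1(w_1,x_1)\cdots\Y_n(w_n,x_n)$ commute with $P$.
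\end{itemize}
The datum is \emph{finite} if $P$ and the weight spaces of all $M_j$ are finite dimensional. Finite data are the ones used in \cite{H3}.

Put $t_j=e^{2\pi iz_j}$ and $q=e^{2\pi i\tau}$. Extend the indices to $\Z$ by $z_{j+n}=z_j+\tau$ and $W_{j+n}=W_j$. Put $\tau_j=z_{j+1}-z_j$, $q_j=e^{2\pi i\tau_j}$ and $\theta_j=q_j\partial/\partial q_j$, so that $q=q_1\cdots q_n$. The \emph{pseudo-trace} of the datum is the map sending $w_1\otimes\cdots\otimes w_n$ to
\begin{align}\label{trace}
&\tr^\phi_{M_0}\Y_1(\U(t_1)w_1,t_1)\cdots\Y_n(\U(t_n)w_n,t_n)\,q^{L(0)-\frac{c}{24}}\nonumber\\
&\qquad=\tr^\phi_{M_0}I_1(w_1)q_1^{L(0)-\frac{c}{24}}\cdots I_n(w_n)q_n^{L(0)-\frac{c}{24}}.
\end{align}
Taking direct sums of data shows that the pseudo-traces form a vector space.

Let $\mathcal{S}$ be the space of finite sums of series $\bq^rf$, where $\bq^r=\prod q_j^{r_j}$ with $r\in\C^n$, and $f\in\C[[q_1,\dots,q_n]][\log q_1,\dots,\log q_n]$. A linear map $\bW\to\mathcal{S}$ is \emph{bounded} if the finitely many $r$ and a bound for the degree in the logarithms can be chosen independently of $w$. Pseudo-traces are bounded. We call a series \emph{convergent} if its power series converge for all $|q_j|<1$, and we then evaluate it with $\log q_j=2\pi i\tau_j$.

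\subsection{Genus-one conformal blocks}

Let $\D$ be the set of $(z_1,\dots,z_n,\tau)\in\C^n\times\HH$ such that $z_1,\dots,z_n$ are distinct modulo $\Z+\Z\tau$. Let $\D_0\subset\D$ be the convex subset on which all $\tau_j$ lie in $\HH$. Meromorphic functions of $z$ will always have their poles in the classes of the $z_j$. For such a function $f$ put
$$v[f]=\sum_{j=1}^n2\pi i\res_yf(z_j+y)Y(v,y)_j,$$
where the subscript $j$ indicates the tensor factor of $\bW$ on which an operator acts.

\begin{defn}
A \emph{block} on an open subset of $\D$, or of its universal cover, is a linear map $F$ from $\bW$ to the holomorphic functions such that, at every point,
\begin{align}
F(v[f]w)&=0&&\text{if $f$ has periods $1$ and $\tau$},\label{B1}\\
\partial_{z_j}F(w)&=F(L(-1)_jw),\label{B2}\\
2\pi i\,\partial_\tau F(w)&=F(\omega[g]w)&&\text{if $g(z+1)=g(z)$ and $g(z+\tau)=g(z)-1$}.\label{B3}
\end{align}
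\end{defn}

By \eqref{B1} and \eqref{B2}, a block on $\D_0$ depends only on $\tau_1,\dots,\tau_n$. For $n=1$ we recover the one-point blocks of \cite{H3}. For $\sigma=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)\in SL(2,\Z)$ and any branch of $\log(\gamma\tau+\delta)$, put
$$(F|\sigma)(w;z;\tau)=F\Big((\gamma\tau+\delta)^{-L(0)}w;\frac{z}{\gamma\tau+\delta};\frac{\alpha\tau+\beta}{\gamma\tau+\delta}\Big),$$
where $L(0)=\sum_jL(0)_j$.

\begin{lemma}\label{covariance}
If $F$ is a block, so is $F|\sigma$.
\end{lemma}
\begin{proof}
Put $\widehat F(w;z;\lambda_1,\lambda_2)=F(\lambda_1^{-L(0)}w;z/\lambda_1;\lambda_2/\lambda_1)$. The conditions on $F$ are equivalent to \eqref{B1} and \eqref{B2} for $\widehat F$ and the lattice $\Z\lambda_1+\Z\lambda_2$, together with
$$\widehat F(\omega[g]w)=-2\pi i(\kappa_1\partial_{\lambda_1}+\kappa_2\partial_{\lambda_2})\widehat F(w)\qquad\text{if }g(z+\lambda_a)=g(z)+\kappa_a\quad(a=1,2).$$
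Indeed, for $\kappa_1=0$ this is \eqref{B3}, and for $g=z$ it follows from \eqref{B2} and the homogeneity of $\widehat F$. These conditions do not depend on the oriented basis of the lattice. Finally, $F|\sigma=\widehat F(w;z;\gamma\tau+\delta,\alpha\tau+\beta)$.
\end{proof}

With $t=e^{2\pi iz}$ and $f\in\OO_+$, put
$$E_{j,f}=\sum_{k\in\Z}f(q^kt/t_j),\qquad Z_j=\sum_{k\ge0}f_0(q^kt/t_j)+\sum_{k<0}\big(f_0(q^kt/t_j)-1\big).$$
Then $Z_j(z+\tau)=Z_j(z)-1$ and $Z_{n+1}=Z_1+1$. Comparison of polar parts shows that the $E_{j,f}$ and the $Z_{j+1}-Z_j$, for $1\le j\le n$, span the elliptic functions.

Let $\mathcal{R}$ be the ring of holomorphic functions on $\D$ which on $\D_0$ are given by convergent power series in $q_1,\dots,q_n$. The Laurent coefficients of $E_{j,f}$ and $Z_j$ at each $z_k$ lie in $\mathcal{R}$, because every $q^mt_k/t_j$ is a monomial in the $q_l$ or the inverse of one. We can therefore define a \emph{formal block} to be a bounded map $F:\bW\to\mathcal{S}$ satisfying \eqref{B1} for this spanning set, \eqref{B2}, and \eqref{B3} for $g=Z_1$. Here $\partial_{z_j}=2\pi i(\theta_{j-1}-\theta_j)$ and $\partial_\tau=2\pi i\theta_n$. A convergent formal block is a block on $\D_0$.

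For a bounded map $F$ and $a\ne0$, define
\begin{equation}\label{Phi}
\Phi_j(v,a;w)=\begin{cases}\ \ \sum_{k\ge j}(t_k/t_j)^aF(v(s^a)_kw),&a>0,\\[2pt] -\sum_{k<j}(t_k/t_j)^aF(v(s^a)_kw),&a<0,\end{cases}
\end{equation}
where $k$ runs over $\Z$. Let $\Phi_j(v,0;w)$ be $F(v[Z_j]w)$, with the residues taken at $z_j,\dots,z_{j+n-1}$. These series depend only on $j$ modulo $n$.

\begin{lemma}\label{ward}
A bounded map $F$ is a formal block if and only if, for all $j,v,w$ and $f\in\OO$,
\begin{align}
F(v(f)_jw)&=\sum_af^\infty_a\,\Phi_j(v,a;w)-\sum_af^0_a\,q_j^a\,\Phi_{j+1}(v,a;w),\label{W}\\
\theta_{j-1}F(w)&=\Phi_j(\varpi,0;w).\label{Dq}
\end{align}
\end{lemma}
\begin{proof}
The contribution of the point $z_k$ to $v[E_{j,f}]$ or $v[Z_j]$ is computed by expanding $f(st_k/t_j)$ or $f_0(st_k/t_j)$. We use the expansion at $0$ if $k>j$ and the expansion at $\infty$ if $k<j$. This shows that the left side of \eqref{W} minus the right side equals
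$$\begin{cases}0&\text{if $f=f_0$, or $f=s^a$ with $a\ne0$},\\ F(v[E_{j,f}]w)&\text{if }f\in\OO_+,\\ F(v[Z_{j+1}-Z_j]w)&\text{if }f=1.\end{cases}$$
These $f$ span $\OO$, so \eqref{W} is equivalent to \eqref{B1}. Equation \eqref{B3} is \eqref{Dq} for $j=1$. By \eqref{W} with $f=1$, equation \eqref{B2} is the difference of \eqref{Dq} for $j$ and for $j+1$.
\end{proof}

\begin{prop}\label{trace-block}
Every pseudo-trace is a formal block.
\end{prop}
\begin{proof}
Let $\Phi'_j(v,a;w)$ be the right side of \eqref{trace} with $v_{[a]}$ inserted immediately to the left of $I_j(w_j)$. This is defined: by \eqref{jac} with $f=s^a$ we can move $v_{[a]}$ to the far left, so the operator commutes with $P$. By \eqref{jac}, cyclicity and $v_{[a]}q_j^{L(0)}=q_j^aq_j^{L(0)}v_{[a]}$, the $\Phi'_j$ satisfy \eqref{W} and \eqref{Dq}. For $f=s^a$ with $a\neq0$, \eqref{W} is a linear system with determinant $1-q^a$, so $\Phi'_j=\Phi_j$ for $a\ne0$. Taking $f=f_0$ gives the same for $a=0$. Now apply Lemma \ref{ward}.
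\end{proof}

The substitutions $T_j:\tau_j\mapsto\tau_j+1$ act on the blocks on $\D_0$.

\begin{lemma}\label{expansion}
Let $F$ be a block on $\D_0$ whose translates under the $T_j$ span a finite-dimensional space. Suppose that there is a real $\nu$ such that $F(w)=O(|q|^\nu)$, for every $w$, on every region $|\Re\tau_j|\le b$, $\Im\tau_j\ge1$. Then $F$ is a convergent formal block.
\end{lemma}
\begin{proof}
Take commuting logarithms of the $T_j$ on the span of the translates. This writes $F$ as a finite sum of terms $\bq^r\prod\tau_j^{k_j}F_{r,k}$ with $F_{r,k}$ periodic. Each $F_{r,k}$ is a combination of translates of $F$ with coefficients in $\bq^{-r}\C[\tau_1,\dots,\tau_n]$. Hence $F_{r,k}(w)$ is meromorphic on the polydisc, with poles along the $q_j=0$ of order bounded independently of $w$. Such expansions are unique, so \eqref{B1}--\eqref{B3} hold formally.
\end{proof}

\section{Associative algebras, bimodules and symmetric linear functions}

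In this section we attach a bimodule to every module and prove the converse of Proposition \ref{trace-block}.

Let $\bA$ be the non-unital algebra generated by orthogonal idempotents $e_k$ ($k\in\N$) and elements $e_kv_{[a]}e_{k+a}$, linear in $v$, subject to the relations of Lemma \ref{cylinder}(2) placed between two idempotents. We put $e_k=0$ for $k<0$, so that these relations are finite sums. Left $\bA$-modules $M=\bigoplus e_kM$ are then the $\N$-graded weak $V$-modules. Since $[\varpi_{[0]},v_{[a]}]=-av_{[a]}$, the formal sum
$$H=\sum_ke_k(\varpi_{[0]}-k)e_k$$
commutes with $\bA$.

For $k,l\in\N$ let $\OO_{kl}$ consist of the $f\in\OO$ which are $O(s^{-k-1})$ at $\infty$ and $O(s^{l+1})$ at $0$. For a module $W$, let $O_{kl}(W)$ be the span of the $v(f)w$ with $f\in\OO_{kl}$. Put
$$B_{kl}(W)=W/O_{kl}(W),\qquad B(W)=\bigoplus_{k,l\in\N}B_{kl}(W).$$
We write $[w]_{kl}$ for the class of $w$, and set it equal to $0$ if an index is negative. Define
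\begin{equation}\label{actions}
v_{[a]}[w]_{k+a,l}=[v(f)w]_{kl},\qquad [w]_{k,l-a}v_{[a]}=-[v(f')w]_{kl}.
\end{equation}
Here $f,f'\in\OO$ are any functions such that $f-s^a$ and $f'$ are $O(s^{-k-1})$ at $\infty$, while $f$ and $f'-s^a$ are $O(s^{l+1})$ at $0$.

By \eqref{U}, $\U(1)$ identifies $B_{00}(V)$, with the product $u*v=u(f_0)v$, with Zhu's algebra $A(V)$ (see \cite{Z}, \cite{H1}). The element $\varpi$ corresponds to $\omega-\frac{c}{24}$. Zhu's commutator formula reads $u*v-v*u\equiv u(1)v$ modulo $O_{00}(V)$.

\begin{prop}\label{bimodule}
The formulas \eqref{actions} make $B(W)$ an $\bA$-bimodule. For every $f\in\OO$,
\begin{equation}\label{jacB}
[v(f)w]_{kl}=\sum_af^\infty_a\,v_{[a]}[w]_{k+a,l}-\sum_af^0_a\,[w]_{k,l-a}v_{[a]}.
\end{equation}
\end{prop}
\begin{proof}
Let $\lambda$ be a linear function on $W$ which vanishes on $O_{kl}(W)$. We have $2\pi i\,dy=ds/s$, and $s^{l+1}(s-1)^{-m}\in\OO_{kl}$ for $m\ge k+l+2$. Hence $s^l\lambda(Y(v,y)w)$, as a Laurent series in $s-1$, has no terms of degree greater than $k+l$. In other words:
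\begin{itemize}
\item[$(*)$] $\lambda(Y(v,y)w)$ is the expansion at $s=1$ of a function $\rho\in\OO$ which is $O(s^k)$ at $\infty$ and $O(s^{-l})$ at $0$.
\end{itemize}
By the residue theorem, $\lambda(v(f)w)$ is the constant term of $f\rho$ at $\infty$ minus its constant term at $0$. So $(*)$ conversely implies that $\lambda$ vanishes on $O_{kl}(W)$. Moreover, the values of $\lambda$ on the right sides of \eqref{actions} are the coefficients of $s^{-a}$ in $\rho$ at $\infty$ and at $0$, respectively. This gives \eqref{jacB} and the vacuum relations, once we know that the actions are well defined.

Fix $u,v,w$ and put $s_j=e^{2\pi iy_j}$. By locality, for large $N$,
$$\Pi=\big((s_1-s_2)(s_1-1)(s_2-1)\big)^N\lambda(Y(u,y_1)Y(v,y_2)w)$$
is a power series in $y_1,y_2$ and is unchanged when the two operators are interchanged. By $(*)$, each of its coefficients in $y_2$ is a Laurent polynomial in $s_1$ with exponents in $[-l,k+2N]$. The same holds with the variables exchanged. So $\Pi$ is a Laurent polynomial in $s_1,s_2$ with these bounds on the exponents. Put $R=\Pi/((s_1-s_2)(s_1-1)(s_2-1))^N$.

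By associativity, $\lambda(Y(Y(u,y_0)v,y_2)w)$ is the expansion of $R(s_2e^{2\pi iy_0},s_2)$. Applying $(*)$ to each coefficient in $y_0$ gives
\begin{equation}\label{total}
R(xs_1,xs_2)=O(x^k)\quad(x\to\infty),\qquad R(xs_1,xs_2)=O(x^{-l})\quad(x\to0).
\end{equation}

Let $\lambda'(w)=\lambda(u(f)w)$, with $f$ as in \eqref{actions}. Then $\lambda'(Y(v,y_2)w)$ is the expansion of the coefficient of $s_1^{-a}$ in $R$ at $s_1=\infty$. This coefficient is $O(s_2^{-l})$ at $0$ by the bounds on $\Pi$, and $O(s_2^{k+a})$ at $\infty$ by \eqref{total}. So $\lambda'$ vanishes on $O_{k+a,l}(W)$, and the left action is well defined. The right action is treated in the same way, expanding at $s_1=0$.

It follows that the values of $\lambda$ on $u_{[a]}v_{[b]}[w]$, on $u_{[a]}[w]v_{[b]}$ with either bracketing, and on $[w]u_{[a]}v_{[b]}$ are the coefficients of $s_1^{-a}s_2^{-b}$ in the expansions of $R$ in the regions
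$$|s_1|\gg|s_2|\gg1,\qquad |s_1|\gg1\gg|s_2|,\qquad 1\gg|s_1|\gg|s_2|,$$
respectively. In particular the two actions commute. Finally, let $R_b(x)\in\OO$ be the coefficient of $s_2^{-b}$ in $R(xs_2,s_2)$ at $s_2=\infty$. The residue theorem for $g(x)R_b(x)\,dx/x$ gives \eqref{J} for the left action. Expanding at $s_2=0$ gives it for the right action.
\end{proof}

\begin{thm}\label{factorization}
Let $V$ be any vertex operator algebra and let $W_1,\dots,W_n$ be any modules. Then the formal blocks are exactly the pseudo-traces. If $V$ is $C_2$-cofinite without negative weights and the $W_j$ are grading restricted, every formal block is the pseudo-trace of a finite datum.
\end{thm}
\begin{proof}
Let $F$ be a formal block. Separating the classes of exponents modulo $\Z^n$, we may assume that $F=\sum_{m\in\N^n}F_m\bq^{r+m}$, where $F_m(w)$ is a polynomial of degree at most $\ell$ in the $\log q_j$. Indices $j$ are now read modulo $n$, and $\epsilon_j$ is the $j$-th unit vector.

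Let $\Phi_{j,m}(v,a;w)$ be the coefficient of $\bq^{r+m}$ in $\Phi_j(v,a;w)$. By \eqref{Phi}, it vanishes if $m\notin\N^n$ or $a<-m_{j-1}$. Equation \eqref{W} gives
$$F_m(v(f)_jw)=\sum_{a\ge-m_{j-1}}f^\infty_a\,\Phi_{j,m}(v,a;w)-\sum_{a\le m_j}f^0_a\,\Phi_{j+1,m-a\epsilon_j}(v,a;w).$$
Hence $F_m$ factors through $B_{m_nm_1}(W_1)\otimes B_{m_1m_2}(W_2)\otimes\cdots\otimes B_{m_{n-1}m_n}(W_n)$. Choosing $f$ and $f'$ as in \eqref{actions}, we obtain
\begin{equation}\label{balanced}
F_m(\cdots\otimes v_{[a]}[w_{j+1}]\otimes\cdots)=\Phi_{j+1,m}(v,a;w)=F_{m+a\epsilon_j}(\cdots\otimes[w_j]v_{[a]}\otimes\cdots).
\end{equation}
So the family $(F_m)$ is balanced over $\bA$ between every pair of cyclically adjacent factors.

By \eqref{Dq} and \eqref{balanced}, applying $\partial/\partial\log q_j$ to $F_m$ amounts to inserting $H-r_j$ after the $j$-th factor. Let $\psi$ be the family $(F_m)$ evaluated at $\log q_1=\cdots=\log q_n=0$. Then inserting $(H-r_j)^{\ell+1}$ after the $j$-th factor kills $\psi$, and
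\begin{equation}\label{taylor}
F_m(w)=\psi\big([w_1]_{m_nm_1}q_1^{H-r_1}\otimes\cdots\otimes[w_n]_{m_{n-1}m_n}q_n^{H-r_n}\big).
\end{equation}

Let $\bA_j=\bA/(H-r_j)^{\ell+1}\bA$, with idempotents $e_{j,k}$, and let $\bB_j=\bA_{j-1}\otimes_\bA B(W_j)\otimes_\bA\bA_j$. Let $\bT$ be the tensor algebra of $\bigoplus_j\bB_j$ over $\bigoplus_j\bA_j$, modulo tensors of length greater than $n$. We define a linear function $\psi$ on $\bT$ as follows. It vanishes on tensors of length less than $n$, and on $e_{j,k}\bT e_{j,l}$ for $k\ne l$. On $e_{j,k}\bB_{j+1}\otimes_\bA\cdots\otimes_\bA\bB_{j+n}e_{j,k}$ it is the function above, composed with the cyclic rotation of the factors. By \eqref{balanced}, $\psi$ is well defined and symmetric.

Let $P=\C1\oplus\bT$, and let $\phi$ extend $\psi$ by $\phi(1)=0$. Put $M_j=\bigoplus_ke_{j,k}\bT$. This is a module, with weight space $e_{j,k}\bT=e_{j,k}P$ of weight $r_j+k+\frac{c}{24}$. Each weight space is a cyclic projective right $P$-module. Define
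$$I_j(w)x=\sum_k[w]_{kl}\,x\in\overline{M_{j-1}}\qquad(x\in e_{j,l}\bT).$$
By \eqref{jacB} and Lemma \ref{cylinder}, $I_j$ comes from an intertwining operator, and it commutes with $P$. For an idempotent $e$ and $x\in ePe$, left multiplication by $x$ on $eP$ has trace $\phi(x)$. So \eqref{taylor} says that $F$ is the pseudo-trace of this datum. Together with Proposition \ref{trace-block}, this proves the first assertion.

Now assume the hypotheses of the second assertion. Then $V$ and the $W_j$ have finite length, and their subspaces $C_m$, spanned by the $v_{(-m)}w$, have finite codimension for all $m\ge2$ \cite[Section 3]{H3}. For $f=s^{l+1}(s-1)^{-k-l-2}$, the operator $v(f)$ is a nonzero multiple of $v_{(-k-l-2)}$ plus higher modes. By induction on the weight, $B_{kl}(W_j)$ and $B_{kl}(V)$ are finite dimensional. Taking for $g$ in \eqref{J} the function $f$ of \eqref{actions} shows that $e_k\bA e_l$ is spanned by single modes. It is therefore a quotient of $B_{kl}(V)$.

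Choose a nonzero polynomial $p$ with $p(\varpi)=0$ in $B_{00}(V)$. Then $p(\varpi_{[0]})$ kills the lowest nonzero degree of every $\N$-graded weak module. Choose $N$ so that no $r_j+k$ with $k>N$ is a root of $p$, and put $e=\sum_j\sum_{k\le N}e_{j,k}$. The module $\bA_j/\bA_je\bA_j$ vanishes in degrees at most $N$, so it has no lowest nonzero degree and is zero.

Consequently all the spaces $e_{j,k}\bT e$ are finite dimensional. Also $e_{n,k}=\sum x_\alpha y_\alpha$ with $x_\alpha\in e_{n,k}\bT e$ and $y_\alpha\in e\bT e_{n,k}$. Replace $P$ by $e\bT e$, $\phi$ by the restriction of $\psi$, and $M_j$ by $M_je$. The $x_\alpha$ and the left multiplications by the $y_\alpha$ form a projective basis of $e_{n,k}\bT e$. Left multiplication by $x\in e_{n,k}\bT e_{n,k}$ has trace $\sum\psi(y_\alpha xx_\alpha)=\psi(x)$. So this finite datum has the same pseudo-trace.
\end{proof}

\section{Modular invariance of intertwining operators}

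In this section we isolate a finiteness condition on $\bW$, verify it in the quasi-lisse case, and prove that it implies modular invariance.

Let $C(\bW)$ be the sum of the images in $\bW$ of the operators
$$(v_{(-2)})_j,\qquad (v_{(-1)})_j-(v_{(-1)})_k,\qquad \sum_j(v_{(0)})_j\qquad(v\in V).$$
We call $\bW$ \emph{cofinite} if $\dim\bW/C(\bW)<\infty$. This holds if all the $W_j$ are $C_2$-cofinite.

Recall that $R_V=V/C_2(V)$ is a Poisson algebra and that $W/C_2(W)$ is a Poisson module, with product and bracket given by $v_{(-1)}$ and $v_{(0)}$. One calls $V$ \emph{quasi-lisse} if $R_V$ is finitely generated and its reduced spectrum has finitely many symplectic leaves \cite{AK}. The next proof is the argument of \cite{ES}, applied to a Poisson module. The case $n=1$, $W_1=V$ is used in \cite{AK}.

\begin{prop}\label{quasi-lisse}
If $V$ is quasi-lisse and each $W_j/C_2(W_j)$ is finitely generated over $R_V$, then $\bW$ is cofinite. In particular this holds if $V$ is quasi-lisse of CFT type and the $W_j$ are $C_1$-cofinite.
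\end{prop}
\begin{proof}
Let $M$ be the tensor product over $R_V$ of the $W_j/C_2(W_j)$. It is a finitely generated Poisson module, and $\bW/C(\bW)=M/\{R_V,M\}$. Choose generators $x_1,\dots,x_d$ of $R_V$, and put $S=\C[x_1,\dots,x_d]$. Lift each derivation $\{x_a,\cdot\}$ to a vector field $\xi_a$ on $\C^d$. Let $\mathfrak{D}$ be the Weyl algebra of $\C^d$. Let $\mathcal{M}$ be the quotient of the right $\mathfrak{D}$-module $M\otimes_S\mathfrak{D}$ by the submodule generated by all $\{x_a,m\}\otimes1+m\otimes\xi_a$.

The characteristic variety of $\mathcal{M}$ consists of covectors at points of $\mathrm{Spec}\,R_V$ which annihilate every $\xi_a$. It therefore lies in the union of the conormal bundles of the leaves, and $\mathcal{M}$ is holonomic. By Bernstein's theorem that direct images preserve holonomicity \cite[Theorem 3.2.3]{HTT}, the space $\mathcal{M}\otimes_{\mathfrak{D}}S=M/\sum_a\{x_a,M\}$ is finite dimensional. It surjects onto $M/\{R_V,M\}$.

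The last assertion follows by induction on the weight, since a $C_1$-cofinite module is finitely generated under the operators $v_{(-1)}$.
\end{proof}

\begin{thm}\label{mod-inv}
Let $V$ be a vertex operator algebra and let $W_1,\dots,W_n$ be modules such that $\bW$ is cofinite. Then:
\begin{enumerate}
\item Every pseudo-trace converges on $\D_0$ and extends to a multivalued block on $\D$.
\item The pseudo-traces are exactly the blocks on $\D_0$. They form a space of dimension at most $\dim\bW/C(\bW)$.
\item If $F$ is the extension of a pseudo-trace and $\sigma\in SL(2,\Z)$, every branch of $F|\sigma$ on $\D_0$ is a pseudo-trace.
\end{enumerate}
\end{thm}
\begin{proof}
Choose homogeneous $u_1,\dots,u_d$ which give a basis of $\bW/C(\bW)$. For homogeneous $v$, consider $v[E_{j,f}]$ with $f=s(s-1)^{-2}$, $v[Z_j-Z_k]$ and $v[1]$. Their terms of highest weight are nonzero constant multiples of the three operators defining $C(\bW)$. Their other terms have coefficients in $\mathcal{R}$. By induction on the weight, for every $w$ there are $c_\alpha(w)\in\mathcal{R}$ such that
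\begin{equation}\label{reduce}
F(w)=\sum_\alpha c_\alpha(w)F(u_\alpha)
\end{equation}
for all blocks and all formal blocks $F$. By \eqref{B2} and \eqref{B3}, every first derivative of $\bF=(F(u_\alpha))_\alpha$ is then a matrix over $\mathcal{R}$ times $\bF$. In particular $\theta_j\bF=A_j\bF$, with $A_j$ holomorphic on the unit polydisc.

Let $F$ be a formal block with one class of exponents. Write $\bF=\sum\bF_m\bq^{r+m}$ and $\sum_jA_j=\sum A_{(m)}\bq^m$. Then
$$\Big(\sum_j\Big(r_j+m_j+\frac{\partial}{\partial\log q_j}\Big)-A_{(0)}\Big)\bF_m=\sum_{m'\ne0}A_{(m')}\bF_{m-m'}.$$
The $\bF_m$ lie in a fixed finite-dimensional space. On this space the operator on the left has an inverse of norm $O(1/|m|)$ for large $|m|=\sum m_j$. For $0<\rho<1$, the numbers $a_k=\rho^k\sum_{|m|=k}\|\bF_m\|$ therefore satisfy $a_k\le\frac{C}{k}\max_{k'<k}a_{k'}$ for large $k$, and so are bounded. Thus $F$ converges.

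A local solution of a linear system with holomorphic coefficients on $\D$ continues along every path in $\D$. By \eqref{reduce} every $F(w)$ continues, and \eqref{B1}--\eqref{B3} persist by the identity theorem. With Proposition \ref{trace-block}, this proves (1).

A block on $\D_0$ is determined by the value of $\bF$ at one point, so the blocks form a space of dimension at most $d$. The $A_j$ are bounded where all $\Im\tau_j\ge1$. Gronwall's inequality and \eqref{reduce} then give the growth condition of Lemma \ref{expansion}. So every block on $\D_0$ is a convergent formal block, and it is a pseudo-trace by Theorem \ref{factorization}. This proves (2). Part (3) follows from (1), (2) and Lemma \ref{covariance}.
\end{proof}

\begin{rema}
In the setting of \cite{H3} the $W_j$ are $C_2$-cofinite, and by Theorem \ref{factorization} the datum in (3) can be taken finite. This recovers \cite[Theorem 5.5]{H3} without using the associativity of intertwining operators.
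\end{rema}

\section{Modular invariance with finitely many lowest weights}

We now drop cofiniteness. We say that $V$ has \emph{finite spectrum} if $\omega$ satisfies a nonzero polynomial equation in $A(V)$. This holds if $\dim A(V)<\infty$. It is equivalent to the finiteness of the set of lowest weights of irreducible $\N$-graded weak modules. One direction is Zhu's correspondence, and the other is shown in the proof of Proposition \ref{necessary}.

Until Theorem \ref{zhu} we take $n=1$. Thus a block is a map from a module $W$ to the holomorphic functions on $\HH$. We write $\theta=\theta_1$ and $T=T_1$.

A \emph{word} in a finite set $\Sigma\subset V$ of homogeneous vectors is a product $X=v^1_{(m_1)}\cdots v^k_{(m_k)}$ with $v^j\in\Sigma$. Its \emph{size} is $|X|=\sum(1+|m_j|)$. It changes weights by $O(|X|)$. Put $\varrho(\tau)=(1+|\tau|^2)/\Im\tau$, so that $\varrho\ge\max(2,|\tau|,1/\Im\tau)$.

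\begin{defn}
A block $F$ has \emph{exponential type} if there is a constant $C$ with the following property. For every $w\in W$ and every $\Sigma$ there is $A$ such that
$$|F(Xw;\tau)|\le e^{C\varrho(\tau)}\varrho(\tau)^{(|X|+2)^A}$$
for all words $X$ in $\Sigma$ and all $\tau\in\HH$.
\end{defn}

For fixed $\sigma$, both $\varrho(\sigma\tau)$ and $|\gamma\tau+\delta|^{\pm1}$ are $O(\varrho(\tau))$. The nilpotent part of $L(0)$ commutes with words. By Lemma \ref{covariance}, the blocks of exponential type therefore form a space which is stable under $F\mapsto F|\sigma$.

\subsection{An infinite system of differential equations}

Let $W_{\le d}$ be the sum of the weight spaces whose weights have real part at most $d$ above the minimum. A family of operators $K(q)$ on $W$, defined for $q$ in a disc about $0$, is \emph{tame} if there are $\Sigma$ and $A$ with the following property. For each $d\in\N$, $K(q)$ agrees on $W_{\le d}$ with a sum $\sum_Xc_X(q)X$, where:
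\begin{itemize}
\item the $X$ are words in $\Sigma$ of size at most $(d+2)^A$ which raise weights by at most $A$;
\item the $c_X$ are holomorphic on the disc, and $\sum_X\sup|c_X|\le\exp((d+2)^A)$.
\end{itemize}
Sums and products of tame families are tame. So are $\theta K$ and $(K(q)-K(0))/q$, on a smaller disc. If $y^Nh(y,q)$ is holomorphic near $(0,0)$ for some $N$, then $v(h)$ is tame. This follows from Cauchy's estimates, since $v_{(m)}$ kills $W_{\le d}$ for $m\ge d+\wt v$.

\begin{lemma}\label{system}
Suppose that $p(\varpi)=0$ in $B_{00}(V)$ for a polynomial $p$. There is a tame family $K$ such that, for all blocks $F$, all $w$ and all small $q$,
\begin{equation}\label{sys}
p(\theta)F(w)=q\,F(K(q)w).
\end{equation}
\end{lemma}
\begin{proof}
For tame $K_1,K_2$, write $K_1\equiv K_2$ if there is a tame $K$ with $F((K_1-K_2)w)=qF(Kw)$ for all $F$, all $w$ and small $q$. This relation is preserved by right multiplication by tame families.

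For $g\in\OO$ put $g_j=\partial_y^jg/j!$. The Jacobi identity on $W$ gives
\begin{equation}\label{iterate}
(u(g)v)(f_0)=\sum_{j\ge0}(-1)^j\,u(g_j)\,v(y^jf_0)-\sum_{j\ge0}v\big(f_0(s)g_j(s^{-1})\big)\,u(y^j).
\end{equation}
On $W_{\le d}$, only the terms with $j\le d+C$ are nonzero. Suppose that $g\in\OO_+$ or $g=f_0$. Then each left factor in \eqref{iterate} has the form $a(h)$ with $a\in\{u,v\}$ and $h\in\OO_+$. The only exception is the term $u(f_0)v(f_0)$, which occurs when $g=f_0$.

By Cauchy's estimates in $y$, the function $h$ in the $j$-th term satisfies $|h(s)|\le C^{j+1}\min(|s|,|s|^{-1})$ for $|s|\le\frac14$ and for $|s|\ge4$. Equation \eqref{B1} for $E_{1,h}$ gives
$$F(a(h)w')=-qF(a(\tilde h)w'),\qquad \tilde h=q^{-1}\sum_{k\ne0}h(q^ks).$$
Here $\tilde h$ is holomorphic and $O(C^{j+1})$ on a neighborhood of $(y,q)=(0,0)$ independent of $j$. After this substitution the sums in \eqref{iterate} are tame. Hence
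$$x(f_0)\equiv0\quad\text{for }x\in O_{00}(V),\qquad (u*v)(f_0)\equiv u(f_0)v(f_0).$$
Put $L=\varpi(f_0)$. Define powers in $V$ by $\varpi^{*0}=\one$ and $\varpi^{*k}=\varpi^{*(k-1)}*\varpi$. By induction $\varpi^{*k}(f_0)\equiv L^k$. Therefore $p(L)\equiv0$.

By \eqref{B3}, $\theta F(w)=F(\varpi[Z_1]w)$. The family $\varpi[Z_1]$ is tame and equals $L$ at $q=0$. Thus $\theta^kF(w)=F(L_kw)$, where $L_0=1$ and $L_{k+1}=\varpi[Z_1]L_k+\theta L_k$. Each $L_k$ is tame with $L_k(0)=L^k$, so $L_k\equiv L^k$. This proves \eqref{sys}.
\end{proof}

\subsection{Blocks of exponential type}

\begin{thm}\label{exp-type}
Let $V$ have finite spectrum and let $W$ be any module. Then every block of exponential type is a convergent pseudo-trace. In particular, the convergent pseudo-traces of exponential type form a modular invariant space.
\end{thm}
\begin{proof}
Let $F$ be such a block. Take a monic $p$ of positive degree and a family $K$ as in Lemma \ref{system}. Choose $y_0\ge1$ so that \eqref{sys} and the bounds on $K$ hold for $\Im\tau\ge y_0$.

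We say that a block $G$ has \emph{decay} $\nu$ if for all $w$, $\Sigma$ and $b$ there is $A$ such that
$$|G(Xw;\tau)|\le|q|^\nu\exp((|X|+2)^A)\qquad(|\Re\tau|\le b,\ \Im\tau\ge y_0)$$
for all words $X$ in $\Sigma$. On this region $\varrho\le\Im\tau+1+b^2$, and $\varrho^D\le D^De^{\varrho}$ for $D\ge1$. So $F$ has some decay $\nu_0$.

\emph{Step 1: improving the decay.} Let $Q(T)=\prod_r(T-e^{2\pi ir})$, where $r$ runs over the roots of $p$ with multiplicity. For any holomorphic $g$,
$$(T-e^{2\pi ir})g(\tau)=2\pi i\int_0^1e^{2\pi ir(1-x)}\big((\theta-r)g\big)(\tau+x)\,dx.$$
So $|Q(T)g(\tau)|\le C\sup_{0\le x\le\deg p}|p(\theta)g(\tau+x)|$. Apply this to $g=G(Xw)$, and use \eqref{sys} and the tameness of $K$ with $d=O(|X|+1)$. We find that if $G$ has decay $\nu$, then $Q(T)G$ has decay $\nu+1$. Hence, for some $k$, the block $G=Q(T)^kF$ has a decay $\nu\ge1+\max_r\Re r$. We shall show that $G=0$.

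\emph{Step 2: decay on the imaginary axis.} Put $\|g\|_\mu=\sup_{y\ge y_0}|g(iy)|e^{2\pi\mu y}$. Suppose that $g=O(|q|^\nu)$ on a vertical strip about the imaginary axis. By Cauchy's estimates the same holds for its derivatives on a smaller strip. For a root $r$, in the real variable $q=e^{-2\pi y}$,
$$g(q)=q^r\int_0^q\big((\theta-r)g\big)(x)\,x^{-r-1}\,dx.$$
Therefore $\|g\|_\mu\le\|(\theta-r)g\|_\mu$ for $\mu\ge\nu$, and so $\|g\|_\mu\le\|p(\theta)g\|_\mu$. By \eqref{sys}, for $w'\in W_{\le d}$ and $\mu\ge\nu$,
$$\|G(w')\|_{\mu+1}\le\sum_X\sup|c_X|\;\|G(Xw')\|_\mu.$$
Iterate this $N$ times, starting from a fixed $w$. The weights grow at most linearly in $N$. So the sizes of the resulting words, and the logarithm of the sum of their coefficients, are bounded by a polynomial in $N$. Since $G$ has decay $\nu$, there is $B>1$ such that $\|G(w)\|_{\nu+N}\le\exp(N^B)$ for all $N\ge2$. Taking $N=\lfloor y^{1/B}\rfloor$ gives, for large $y$,
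\begin{equation}\label{flat}
|G(w;iy)|\le\exp(Cy-2\pi y^{1+1/B}).
\end{equation}

\emph{Step 3: vanishing.} Choose $1<a<1+1/B$, and put $\tau=i(1+\zeta)$. In the sector $|\arg\zeta|\le\pi/(2a)$ we have $\varrho(\tau)=O(1+\Re\zeta)$. The block $G$ has exponential type, being a combination of translates of $F$. So for large $C$ the function $g=e^{-C\zeta}G(w;\tau)$ is bounded in the sector. As a function of $\xi=\zeta^a$ it is bounded on the right half-plane. By \eqref{flat} it decays faster than every exponential on the positive axis.

For $N>0$, the Phragm\'en--Lindel\"of principle in the two quadrants shows that $e^{N\xi}g$ is bounded on the half-plane. It is then bounded by the supremum of $|g|$ on the imaginary $\xi$-axis. Letting $N\to\infty$ gives $g=0$.

Thus $Q(T)^kF=0$. Since $F$ has decay $\nu_0$, Lemma \ref{expansion} shows that $F$ is a convergent formal block. It is a pseudo-trace by Theorem \ref{factorization}.
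\end{proof}

\subsection{Trace functions}

For an irreducible ordinary module $M$ put $Z_M(v;\tau)=\tr_Mv_{[0]}q^{L(0)-\frac{c}{24}}$. Recall that $V$ is \emph{rational} if its $\N$-graded weak modules are completely reducible. In that case $A(V)$ is finite dimensional and semisimple \cite{DLM2}.

\begin{thm}\label{zhu}
Let $V$ be a strongly finitely generated vertex operator algebra of CFT type. Then each $Z_M$ converges on $\HH$. Moreover:
\begin{enumerate}
\item If $V$ has finite spectrum, then $Z_M|\sigma$ is a convergent pseudo-trace for every $\sigma\in SL(2,\Z)$.
\item If $\dim A(V)<\infty$, then the $Z_M|\sigma$ span a finite-dimensional space.
\item If $A(V)$ is finite dimensional and semisimple, in particular if $V$ is rational, then there are constants $\rho_{MM'}(\sigma)$ such that
$$Z_M|\sigma=\sum_{M'}\rho_{MM'}(\sigma)Z_{M'},$$
where $M'$ runs over the irreducible modules. For every $n$, the traces \eqref{trace} of $n$ vertex operators on $M$ converge, extend to $\D$, and transform with the same constants.
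\end{enumerate}
\end{thm}
\begin{proof}
By Propositions \ref{growth} and \ref{trace-block}, $Z_M$ is a block of exponential type. So (1) follows from Theorem \ref{exp-type}.

Let $F=\sum_{m\ge0}F_mq^{r+m}$ be a formal block with $W=V$. By the proof of Theorem \ref{factorization}, $F_0$ is a symmetric linear function on $B_{00}(V)$ with values in $\C[\log q]$, and
\begin{equation}\label{leading}
\Big(r+\frac{\partial}{\partial\log q}\Big)F_0(v)=F_0(\varpi*v).
\end{equation}
If $p(\varpi)=0$, then $F_0=0$ unless $p(r)=0$, and the degree of $F_0$ in $\log q$ is less than $\deg p$. If $\dim A(V)<\infty$, there are thus finitely many possible leading exponents, each with a finite-dimensional space of leading coefficients. So the formal blocks form a finite-dimensional space, and (2) follows from (1).

In case (3), $B_{00}(V)=\prod_M\mathrm{End}\,M_0$, where $M_0$ is the lowest weight space of the irreducible $\N$-graded weak module $M$. These modules are ordinary by Proposition \ref{growth}. On each factor, $\varpi$ acts by the scalar $h_M-\frac{c}{24}$, where $h_M$ is the lowest weight. By \eqref{leading}, $F_0$ is a constant linear combination of the traces on those $M_0$ with $h_M-\frac{c}{24}=r$. Subtracting the same combination of the $Z_M$ raises the leading exponent. After finitely many steps we reach $0$. So every formal block is a combination of the $Z_M$, and (1) gives the formula.

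Finally let $W_1=\cdots=W_n=V$. For $j\ge2$, apply $v[Z_j-Z_1]$ to a tensor whose factors in positions $j,\dots,n$ equal $\one$. The result is the same tensor with $v$ in position $j$, plus tensors which still have $\one$ in positions $j,\dots,n$. So \eqref{B1} expresses every $F(w)$ as an $\mathcal{R}$-linear combination of values of $F$ on $V\otimes\one\otimes\cdots\otimes\one$; this is Zhu's recursion. On that subspace the $n$-point trace is $Z_M$. This gives convergence and extension. By Lemma \ref{covariance} it also reduces the transformation law to the case $n=1$.
\end{proof}

\section{Necessity of the hypotheses}

We first show that Theorem \ref{mod-inv} is false if only finite-dimensional algebras $P$ are allowed.

\begin{prop}\label{example}
Let $V$ be the simple affine vertex operator algebra of $\mathfrak{sl}_2$ at level $-\frac43$. Then $V$ is quasi-lisse, and $Z_V(\one;-1/\tau)$ is not the value at $\one$ of a pseudo-trace with $\dim P<\infty$.
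\end{prop}
\begin{proof}
The level is admissible, so $V$ is quasi-lisse (see \cite{AK}). We have $c=-6$ and $Z_V(\one;\tau)=(\eta(3\tau)/\eta(\tau))^3$ \cite{KW}. Hence
$$Z_V(\one;-1/\tau)=3^{-3/2}\big(\eta(\tau/3)/\eta(\tau)\big)^3=3^{-3/2}q^{-1/12}+\cdots.$$
If $\dim P<\infty$, the module $M_0$ of the datum has finite-dimensional weight spaces. On a lowest weight space, $L(0)$ is a positive multiple of the Casimir operator of a finite-dimensional $\mathfrak{sl}_2$-module. So all weights are nonnegative, and all exponents of the pseudo-trace are at least $\frac14$.
\end{proof}

The next result is a converse of Theorem \ref{zhu}(1). It applies, for example, whenever $A(V)$ is commutative.

\begin{prop}\label{necessary}
Let $V$ be strongly finitely generated and of CFT type, and suppose that all its irreducible $\N$-graded weak modules are ordinary. If $Z_M|\sigma$ is a convergent pseudo-trace for all $M$ and $\sigma$, then $V$ has finite spectrum.
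\end{prop}
\begin{proof}
Suppose that $V$ does not have finite spectrum. Any vertex operator algebra is defined over a countable subfield $\Bbbk\subset\C$, and $\mathrm{Aut}(\C/\Bbbk)$ is transitive on the numbers transcendental over $\Bbbk$. Let $h$ be such a number. If $\omega-h$ were invertible in $A(V)$, the same would hold for all conjugates of $h$. These uncountably many inverses would be linearly dependent, and $\omega$ would be algebraic. So the central element $\omega-h$ annihilates a simple $A(V)$-module, and $h$ is the lowest weight of an irreducible $\N$-graded weak module $M$. In particular there are infinitely many lowest weights.

By hypothesis $M$ is ordinary. Conjugating it gives a module $M'$ with the same graded dimensions and with lowest weight $h'\ne h$. Put $g_1=Z_M(\one;-1/\tau)$ and $g_2=Z_{M'}(\one;-1/\tau)$. Then $g_2=e^{a/\tau}g_1$ with $a\ne0$, so
$$\tau^2(g_1\partial_\tau g_2-g_2\partial_\tau g_1)=-ag_1g_2.$$
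Suppose that $g_1$ and $g_2$ are convergent elements of $\mathcal{S}$. Order the exponents by real part and then by imaginary part, and let $q^{r_j}P_j(\tau)$ be the leading term of $g_j$. The leading terms of the equation give
$$\partial_\tau\log(P_2/P_1)=-a\tau^{-2}-2\pi i(r_2-r_1).$$
This is impossible, since the logarithmic derivative of a rational function has only simple poles.
\end{proof}

\appendix
\section{The growth of trace functions}

In this appendix $V$ is of CFT type and is strongly generated by a finite set $\Gamma$ of homogeneous vectors of positive weight. The letters $C$ and $A$ denote constants which may change from line to line.

\begin{prop}\label{growth}
Let $M=\bigoplus_{k\in\N}M_k$ be an irreducible $\N$-graded weak module with $0<\dim M_0<\infty$. Then $\dim M_k\le Ce^{C\sqrt k}$, so $M$ is ordinary. The series $Z_M$ converges and has exponential type.
\end{prop}
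\begin{proof}
Fix $N\in\N$. A \emph{monomial} is a product $\mu=a^1_{[m_1]}\cdots a^r_{[m_r]}$ with $a^j\in\Gamma$, acting on a given $M_l$. We put $\wt\mu=\sum\wt a^j$. We call $\mu$ \emph{confined} if its initial, intermediate and final degrees are all at most $N$. The \emph{mass} of a linear combination is the sum of the absolute values of its coefficients.

\emph{Step 1: reduction to generators.} Let $v$ be homogeneous. We claim that there is $A_v$, independent of $N$, with the following property. For $k,l\le N$, the operator $v_{[l-k]}:M_l\to M_k$ is a combination of confined monomials of weight at most $\wt v$, with mass at most $(N+2)^{A_v}$.

We use induction on $\wt v$, the case $v=\one$ being clear. Modulo vectors of lower weight, $v$ is a combination of vectors $a(g)u$ with $a\in\Gamma$, $g=(s-1)^{-m}$, $m\ge1$ and $\wt a+\wt u\le\wt v$. Here $g^\infty_j=0$ for $j\ge0$ and $g^0_j=0$ for $j<0$. So the intermediate degrees in \eqref{J} are at most $\max(k,l)$. There are at most $2N+2$ nonzero terms, with coefficients polynomially bounded in $N$. The claim follows.

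\emph{Step 2: ordering.} By \eqref{J} with $g=s^m$, for $a,b\in\Gamma$,
$$[a_{[m]},b_{[m']}]=\sum_{j\ge0}\frac{(2\pi i)^{j+1}m^j}{j!}(a_{(j)}b)_{[m+m']},$$
and $\wt(a_{(j)}b)<\wt a+\wt b$. Call a monomial \emph{ordered} if its indices increase weakly from left to right, ties being broken by a fixed order on $\Gamma$. Call it \emph{normal} if in addition all its indices are negative.

A confined monomial $\mu$ can be ordered by at most $(\wt\mu)^2$ adjacent transpositions. None of them increases an intermediate degree. By Step 1, each produces an error which is a combination of confined monomials of weight less than $\wt\mu$, with mass at most $(N+2)^{A_0}$. Here $A_0$ depends only on $\Gamma$. An ordered monomial applied to $u\in M_0$ is either zero, or a normal monomial applied to the image of $u$ under some zero modes.

By induction on the weight, $M$ is spanned by normal monomials applied to $M_0$. Counting partitions with $|\Gamma|$ colors gives the bound on $\dim M_k$.

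\emph{Step 3: a norm.} Fix a norm on $M_0$, and let $D=(N+1)\max_{a\in\Gamma}\wt a$. Choose $\lambda=C(N+2)^{A_0+2}$ at least as large as $2D^2(N+2)^{A_0}$ and as the norms of the $a_{[0]}$ on $M_0$, for $a\in\Gamma$. For $x\in\bigoplus_{k\le N}M_k$ put
$$\|x\|=\inf\Big\{\sum_\mu\lambda^{\wt\mu}\|u_\mu\|\ \Big|\ x=\sum_\mu\mu u_\mu,\ u_\mu\in M_0\Big\},$$
where $\mu$ runs over the finitely many confined normal monomials. This is a quotient norm on a finite-dimensional space.

We claim that $\|\mu u\|\le2\lambda^{\wt\mu}\|u\|$ for every $u\in M_0$ and every confined $\mu$ of weight at most $D$. Indeed, by Step 2 and induction on $\wt\mu$,
$$\|\mu u\|\le\lambda^{\wt\mu}\|u\|+D^2(N+2)^{A_0}\cdot2\lambda^{\wt\mu-1}\|u\|\le2\lambda^{\wt\mu}\|u\|.$$
A confined normal monomial has at most $N$ factors, so the claim applies to it after multiplication by one more factor. Thus, between degrees at most $N$, each $a_{[m]}$ with $a\in\Gamma$ has norm at most $2\lambda^{\wt a}$. By Step 1, for each $v\in V$ the modes $v_{[m]}$ between such degrees have norm at most $(N+2)^{A'_v}$, with $A'_v$ independent of $N$.

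\emph{Step 4: words.} Fix $u\in V$ and $\Sigma$, and let $X$ be a word in $\Sigma$. Choose an integer $E=O(|X|+1)$ which bounds the absolute values of the indices in $X$, the weights of the elements of $\Sigma$, and the weights of all partial products applied to $u$.

On vectors of weight at most $E$, a factor $v_{(m)}$ of $X$ equals $v(g)$, where $g=\sum_{j=m}^{2E}c_j(s-1)^j$ is the truncated expansion of $y^m/(2\pi i)$ in powers of $s-1$. Cauchy's estimates give $|c_j|\le C^E$. We have $g^\infty_j=0$ for $j>2E$ and $g^0_j=0$ for $j<0$.

Apply \eqref{J} once for each factor of $X$. This expresses $(Xu)_{[0]}$ on $M_k$ through products of at most $|X|+1$ modes of vectors in $\Sigma\cup\{u\}$. All degrees involved are at most $N=k+2E(|X|+1)$. Each application produces at most $2N+2$ terms, with coefficients at most $(N+2)^{CE}$. A trace is bounded by the dimension times any operator norm. Step 3 therefore gives
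$$|\tr_{M_k}(Xu)_{[0]}|\le Ce^{C\sqrt k}(k+2)^{e},\qquad e=(|X|+2)^A,$$
where $C$ depends only on $M$, and $A$ depends on $M$, $u$ and $\Sigma$.

With $y=\Im\tau$ we have $C\sqrt k-\pi ky\le C^2/(4\pi y)$ and
$$\sum_{k\ge0}(k+2)^e\exp(-\pi ky)\le\big(Ce(1+1/y)\big)^{e+1}.$$
Also $|q^{h_M-c/24}|\le\exp(C|\tau|)$, where $h_M$ is the lowest weight of $M$. Since $\varrho\ge\max(2,|\tau|,1/y)$, these estimates give the convergence of $Z_M(Xu;\tau)$ and the bound defining exponential type.
\end{proof}

\end{document}
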